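\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\operatorname{\bf E}}
\renewcommand{\P}{\operatorname{\bf P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Sim}{\mathcal{S}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Noise Stability and Non-Interactive Simulation are Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Borell's inequality and the Majority is Stablest Theorem treat special cases of one question: which joint distributions can two parties produce, without communicating, from unlimited samples of a correlated source? The answer is known to be computable to any precision. We prove that the exact question is undecidable, even for one fixed erasure source and fixed output alphabets. We also show that the achievable distributions have no single-letter description, and that no proof system proves all true noise stability statements for this source. The main tool is a rigidity theorem, proved by induction on coordinates, which forces an optimal protocol to scan an infinite list of samples.
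\end{abstract}

\section{Introduction}

The Majority is Stablest Theorem \cite{MOO} bounds the probability that a balanced function with small influences takes the same value on two correlated inputs. Its consequences for Max-Cut \cite{KKMO} depend on the bound being exact. De, Mossel and Neeman \cite{DMN13} derived the theorem, together with Borell's inequality \cite{Bor}, by induction on the dimension from the properties of one explicit function $J_\rho$. They also carried out the argument in the Sum of Squares (SoS) proof system.

One may hope that every noise stability problem has a solution of this kind: a finite formula for the answer, and a finite proof that it is right. We show that both hopes fail, and that the general problem is undecidable.

\subsection{Noise stability and simulation}

The general problem allows any correlated source and any number of output values.

\begin{definition}
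Let $(X_i,Y_i)_{i\le n}$ be independent samples from a source $\mu$, and let $U,V$ be finite sets. In a \emph{protocol}, Alice computes $f(X)\in U$ and Bob computes $g(Y)\in V$. Each may use private coins. Let $\Sim(U,V)$ be the closure of the set of laws of $(f(X),g(Y))$, over all $n$ and all protocols. Its members are called \emph{simulable}.
\end{definition}

Suppose that $\mu$ is a Gaussian pair with correlation $\rho>0$ and that the outputs are bits with means $p,q$. Borell's inequality then says that a law is simulable exactly when
\[
J_{-\rho}(p,q)\le \P[f=g=1]\le J_\rho(p,q),
\]
where $J_\rho(p,q)$ is the probability of the Gaussian quadrant whose sides have measures $p$ and $q$. Majority is Stablest gives the same upper bound, asymptotically, for low influence functions of correlated bits. Larger outputs are much harder: see Heilman \cite{Hei} for a recent solution of the three-part Gaussian problem in a range of correlations.In information theory the problem is called \emph{non-interactive simulation}. It goes back to G\'acs and K\"orner \cite{GK} and Witsenhausen \cite{Wit}, and was studied systematically by Kamath and Anantharam \cite{KA}. Ghazi, Kamath and Sudan \cite{GKS} used the machinery behind Majority is Stablest to decide it up to an error, for binary outputs. De, Mossel and Neeman \cite{DMN18} removed the restriction on the outputs, and Ghazi, Kamath and Raghavendra \cite{GKR} improved the bounds.

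\begin{theorem}[\cite{DMN18,GKR}]\label{thm:gap}
For a finite source with rational probabilities, the total variation distance from a rational law $Q$ to $\Sim(U,V)$ can be computed to any given precision.
\end{theorem}

This does not tell us whether the distance is zero. The variant with a security requirement is decidable exactly \cite{BMNP}. As far as we know, the original problem has remained open.

\paragraph{Question:} Is there an algorithm that decides whether a given distribution is simulable?

\paragraph{Main Result:} There is no such algorithm, even when the source and the output alphabets are fixed.\\

Throughout the paper we fix a rational $0<\delta\le10^{-22}$ and use the following \emph{erasure source}. Alice's symbol $X_i$ is uniform on $\Sigma=\{0,1,2,3,4\}$. Bob sees $Y_i=X_i$ with probability $\delta$, and otherwise he gets $Y_i=*$.

\begin{theorem}\label{thm:main}
There are finite sets $U,V$ such that it is undecidable whether a given rational law on $U\times V$ belongs to $\Sim(U,V)$. This problem is complete for the co-recursively enumerable sets.
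\end{theorem}

By Theorem~\ref{thm:gap}, it follows that no computable function of the denominators of a non-simulable $Q$ is a positive lower bound on its distance from $\Sim(U,V)$.

Information theorists usually ask for a \emph{single-letter} description. By this we mean a formula that quantifies over finitely many auxiliary random variables with bounded alphabets, and combines polynomial equations and inequalities in their probabilities and entropies. Very small alphabets already rule this out.

\begin{theorem}\label{thm:formula}
For $|U|=4$ and $|V|=5$, the set $\Sim(U,V)$ has no single-letter description. It is not definable in any o-minimal expansion of the real field.
\end{theorem}

The proofs start from an extremal problem. Alice must output an unbiased sign. Bob may abstain but must not be wrong, and he wants to answer as often as possible. Since five is odd, no function of finitely many symbols is unbiased. We show that the optimal strategy is essentially unique: Alice scans a list of coordinates until she meets a symbol other than a designated blank. Thus three linear conditions on the outputs force an infinite ordered structure inside the protocol. By merging such lists we force arithmetic relations between their stopping times, and these relations simulate a counter machine.

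Several ideas are borrowed. Distilling a bit from an erasure source was studied by Yang \cite{Yang}. The scanning strategy is a lexicographic set, as in the edge-isoperimetric theorems of Harper and Lindsey \cite{Har,Lin}. Passing from approximate to exact structure by comparing a small gain with a larger loss follows Ellis, Keller and Lifshitz \cite{EKL}. Encoding machines by piecewise affine maps of the integers is due to Conway \cite{Con}, and hiding a coloring by a random symmetry comes from zero-knowledge proofs \cite{GMW}. Undecidability results in the same spirit are known for graph densities \cite{HN}, quantum correlations \cite{FMS} and network coding \cite{Li}; we do not use them.

\subsection{Proof systems for noise stability}

A typical noise stability theorem assumes some linear conditions on the outputs and concludes with a linear bound. We only need the simplest conclusion.

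\begin{definition}
A \emph{stability statement} consists of a rational polytope $\Pi$ of laws on $U\times V$ and a set $\mathcal E\subseteq U\times V$. It is \emph{true} if every simulable law in $\Pi$ gives probability zero to $\mathcal E$.
\end{definition}

By compactness, truth means that for every $\eps>0$ there is $\eta>0$ such that, in every dimension, each protocol whose law is within $\eta$ of $\Pi$ has $\P[\mathcal E]\le\eps$. This is the order of quantifiers in Majority is Stablest. The proof in \cite{DMN13} is a finite argument that produces an SoS certificate for every $\eps$. In general no such finite argument exists.

\begin{theorem}\label{thm:proofs}
There are finite sets $U,V$ for which the true stability statements are not recursively enumerable. Hence every sound proof system with finite, mechanically checkable proofs fails to prove some true stability statement.
\end{theorem}

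Our arguments use erasures in an essential way. We do not know whether the same theorems hold when the source is a pair of correlated bits or Gaussians. We have not tried to optimize $\delta$ or the output alphabets.

\section{Protocols and their limits}

Let $\xi_i\in\{0,1\}$ indicate that Bob sees coordinate $i$. The following is immediate from the Efron--Stein decomposition.

\begin{fact}\label{fac:ES}
Let $F$ be a bounded function of $X$ and Alice's coins, and let $\E[F|X]=\sum_SF_S$ be the Efron--Stein decomposition. Then
\[
\E[F|Y]=\sum_SF_S\prod_{i\in S}\xi_i .
\]
The terms are orthogonal, with second moments $\delta^{|S|}\E F_S^2$. In particular, $\Var\E[F|Y]\le\delta\Var F$.
\end{fact}

A simulable law is the limit of a sequence of protocols, indexed by $t=1,2,\dots$. To avoid carrying error terms we fix a nonprincipal ultrafilter on the indices. ``Almost all $t$'' means a set in the ultrafilter. We use the following conventions.

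\begin{itemize}
\item A variable or event of Alice (or Bob) is a sequence of such objects, one for each $t$. The symbols $\P$ and $\E$ denote limits along the ultrafilter, except where we fix $t$. ``Almost surely'' (a.s.) refers to this limiting probability, which is finitely additive.
\item A \emph{coordinate} is a sequence of sample indices. Two coordinates are equal if they agree for almost all $t$, and distinct otherwise. A choice from a fixed finite set is constant for almost all $t$.
\item A \emph{cylinder} prescribes $X_i$, and possibly $Y_i$, at finitely many coordinates. If it prescribes both, then conditioning on it and deleting those coordinates gives another sequence of protocols for the same source.
\end{itemize}

The law of Alice's variables on a cylinder does not depend on which coordinates are erased. The law of Bob's variables does not depend on the symbols at erased coordinates.

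\begin{claim}\label{clm:odds}
Suppose that an event of Bob, of probability $b$, a.s.\ implies an event of Alice, of probability $a$. Then $b(1-a)\le\delta a(1-b)$.
\end{claim}

\begin{proof}
The covariance of the two events is $b(1-a)$. By Fact~\ref{fac:ES} and Cauchy--Schwarz, its square is at most $\delta a(1-a)b(1-b)$.
\end{proof}

\begin{claim}\label{clm:local}
Let $u$ and $\hat u$ be finite-valued variables of Alice and Bob. Suppose that $u=\hat u$ a.s.\ on a cylinder that prescribes $X_i$ and $Y_i$ for $i\in I$. Then $u$ is a.s.\ constant on the cylinder that prescribes only these $X_i$.
\end{claim}

\begin{proof}
Condition on the first cylinder. For each value $c$, apply Claim~\ref{clm:odds} to $\{\hat u=c\}$ and $\{u=c\}$. Their common probability $a$ satisfies $a(1-a)\le\delta a(1-a)$, so it is $0$ or $1$. The law of $u$ is the same on both cylinders.
\end{proof}

\section{Our rigidity theorem}

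In this section we solve the extremal problem from the introduction. All later arguments rest on its equality case.

\begin{definition}
An \emph{entry} is a pair $(i,\sigma)$, where $i$ is a coordinate and $\sigma:\Sigma\to\{-1,0,1\}$ takes the value $0$ once and each other value twice. The symbol with $\sigma=0$ is its \emph{blank}.

A \emph{list} is a sequence of entries $(i_n,\sigma_n)_{n\ge1}$ with distinct coordinates. Its \emph{stopping time} $\tau$ is the first $n$ with $\sigma_n(X_{i_n})\ne0$, and its \emph{value} is $\sigma_\tau(X_{i_\tau})$. It is \emph{visible} if none of $i_1,\dots,i_\tau$ is erased.
\end{definition}

For a list $L$ and a non-blank symbol $s$ of its $n$th entry, let $[L,n,s]$ be the cylinder on which the first $n-1$ entries are blank and $X_{i_n}=s$. Since $\P[\tau>n]=5^{-n}$, probabilities can be computed by summing over these cylinders, even though $\P$ is only finitely additive.

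The value of a list is unbiased, and the list is visible with probability
\[
K=\sum_{n\ge1}4(\delta/5)^n=\frac{4\delta}{5-\delta},\qquad\text{so that}\qquad K=\frac\delta5(4+K).
\]
We say that $(F,G)$ \emph{follows} $L$ if, a.s.\ on each $[L,n,s]$, the variable $F$ is the value of $L$, while $G=F$ if $L$ is visible and $G=0$ otherwise.

We will describe some protocols on infinitely many samples, in which each party reads finitely many lists no further than their stopping times. Their laws are simulable: truncating each list after $n$ entries changes the outputs with probability $O(5^{-n})$. The truncated protocols use no coins.

\begin{theorem}\label{thm:rigid}
Let $F\in\{-1,1\}$ be a variable of Alice and $G\in\{-1,0,1\}$ a variable of Bob, with $\P[G=-F]=0$. Then
\[
\P[G\ne0]\le K+2|\E F|.
\]
If equality holds, then $(F,G)$ follows a list.
\end{theorem}

Throughout the proof we write
\[
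m=\E F,\qquad k=\P[G\ne0],\qquad D=k-K-2|m|.
\]

\subsection{The first coordinate}

We first locate the head of the list approximately.

\begin{claim}\label{clm:first}
If $D\ge0$, there is an entry $(i,\sigma)$ such that $\P[F\ne\sigma(s)\mid X_i=s]\le0.03$ for each non-blank $s$.
\end{claim}

The proof uses a crude relative of the ``it ain't over till it's over'' theorem \cite{MOO}: Bob is rarely confident unless he has seen a decisive symbol. It is a moment calculation, which we defer to Appendix~\ref{app:moment}.

\begin{claim}\label{clm:moment}
Consider a single protocol, and a sign $F$ of Alice with $|\E F|\le0.01$. Call $(i,s)$ \emph{decisive} if $|\E[F|X_i=s]|\ge0.94$, and let $d$ be the number of decisive pairs. Then
\[
\P\big[|\E[F|Y]|\ge0.99\big]\le(d/5+0.06)\,\delta .
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:first}]
Since $2|m|\le k\le1$, each value of $F$ has probability at most $3/4$. Claim~\ref{clm:odds} gives $k\le6\delta$, and so $|m|\le3\delta$.

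Let $h=\E[F|Y]$. We have $\E[1_{G\ne0}(1-Gh)]=2\P[G=-F]=0$, and therefore
\[
\P[|h|\ge0.99]\ge k\ge K\ge0.8\,\delta .
\]
By Claim~\ref{clm:moment}, there are at least four decisive pairs for almost all $t$.

Fix such a $t$, with $|\E F|\le0.01$, and choose four decisive pairs. Give each the sign of $\E[F|X_i=s]$. For each pair, the probability that $X_i=s$ and $F$ differs from this sign is at most $0.03/5=0.006$.

The four signs are not all equal. Otherwise $F$ would take that sign with probability at least $1-(4/5)^4-4\cdot0.006>0.56$.

Two pairs of opposite sign have the same coordinate. Otherwise both would occur with probability $1/25>2\cdot0.006$. So all four pairs have the same coordinate.

Finally, three of them cannot share a sign, as $F$ would take that sign with probability at least $0.6\cdot0.97>0.58$. So there are two of each sign, and they define the entry.
\end{proof}

\subsection{The inductive step}

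We now show that an error at the first coordinate costs more than it can gain.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Assume $D\ge0$, and take $(i,\sigma)$ from Claim~\ref{clm:first}. Rename the symbols so that the blank is $0$. Let $F_s$ be $F$ restricted to $X_i=s$, and let $G_s$ and $G_*$ be $G$ restricted to $Y_i=s$ and $Y_i=*$. Each of the pairs $(F_s,G_s)$ and $(F_s,G_*)$ satisfies the hypothesis of the theorem. With $k_s=\P[G_s\ne0]$ and $k_*=\P[G_*\ne0]$, we have
\begin{equation}\label{eq:split}
k=\frac\delta5\sum_{s\in\Sigma}k_s+(1-\delta)k_* .
\end{equation}

For $s\ne0$ let $\eps_s=\P[F_s\ne\sigma(s)]\le0.03$, and let $\eps=\sum_{s\ne0}\eps_s$. Claim~\ref{clm:odds} gives
\[
\P[G_s=\sigma(s)]\le1-\frac{\eps_s}{\eps_s+\delta}\le1-25\eps_s,
\qquad
\P[G_s=-\sigma(s)]\le2\delta\eps_s .
\]
So $k_s\le1-24\eps_s$. In the same way $\P[G_*=-\sigma(s)]\le2\delta\eps_s$. Using one symbol of each sign, we get $k_*\le2\delta\eps$.

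Let $m_0$ and $D_0$ be the quantities $m$ and $D$ for the pair $(F_0,G_0)$. Since
\[
5m=m_0+\sum_{s\ne0}\sigma(s)(1-2\eps_s),
\]
we have $|m_0|\le5|m|+2\eps$. Hence $k_0\le K+10|m|+4\eps+D_0$. Substituting into \eqref{eq:split},
\[
k\le\frac\delta5\big(4+K+10|m|-20\eps+D_0\big)+2\delta\eps .
\]
Since $K=\frac\delta5(4+K)$, this says that
\begin{equation}\label{eq:contract}
D\le\frac\delta5D_0-2\delta\eps-2(1-\delta)|m| .
\end{equation}

In particular $D_0\ge(5/\delta)D\ge0$, so the argument applies again to $(F_0,G_0)$. As $D\le1$ for every pair, iterating gives $(5/\delta)^nD\le1$ for all $n$. Thus $D=0$, which proves the inequality.

For the same reason $D_0=0$. Now \eqref{eq:contract} gives $\eps=m=0$. It follows that $m_0=0$, $k_*=0$ and $k=k_0=K$. Then \eqref{eq:split} forces $k_s=1$ for all $s\ne0$.

So $F=\sigma(s)$ a.s.\ when $X_i=s\ne0$, Bob answers when he sees such a symbol, and he abstains when $i$ is erased. Take $(i,\sigma)$ as the first entry of the list. The pair $(F_0,G_0)$ again attains equality, and repeating the argument produces the remaining entries.
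\end{proof}

\section{There is no single-letter formula}

The quickest application of Theorem~\ref{thm:rigid} is to attach one more bit to Alice's output.

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Let $U=\{-1,1\}\times\{0,1\}$ and $V=U\cup\{?\}$. Write Alice's output as $(F,\ell)$. Consider the simulable laws in which $\E F=0$, Bob's output is a.s.\ either Alice's output or ``?'', and he answers with probability $K$. Let $T$ be the set of values of $\P[\text{Bob answers and }\ell=1]$ over these laws.

By Theorem~\ref{thm:rigid}, $F$ is the value of a list $L$, and Bob answers exactly when $L$ is visible. By Claim~\ref{clm:local}, $\ell$ is a.s.\ constant on each $[L,n,s]$. Conversely, every choice of these constants gives such a law. Counting the symbols $s$ with $\ell=1$ at each entry, we find
\[
T=\Big\{\sum_{n\ge1}d_n(\delta/5)^n:\ d_n\in\{0,1,2,3,4\}\Big\}.
\]
This set is uncountable. It has measure zero, being covered by $5^n$ intervals of length $(\delta/5)^n$. So it is not a finite union of points and intervals.

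Since $T$ is a linear image of a polyhedral slice of $\Sim(U,V)$, the latter is not definable in an o-minimal structure. A single-letter description would define it in the real exponential field, which is o-minimal by Wilkie's theorem \cite{Wil}.
\end{proof}

\section{Merging lists}

To encode a computation we need to compare the stopping times of different lists, using only finitely many output values.

A \emph{word} will be an eventually periodic infinite word $\omega$ over $\{A,B,C\}$ that uses at least two letters, each of them infinitely often. Let $A,B,C$ also denote lists on disjoint sets of coordinates. Their \emph{$\omega$-merge} is the list whose $n$th entry is the next unused entry of the list $\omega_n$. If the merge stops at time $n$, its \emph{winner} is $\omega_n$. Its value is then the value of the winner.

\begin{definition}\label{def:frame}
Fix a finite family of words that includes $(ABC)^\infty$. Its \emph{frame} is the following protocol, run on three disjoint lists.
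\begin{itemize}
\item Alice outputs the values $v_A,v_B,v_C$, and the winner $w_\omega$ of each merge. We write $v_\omega$ for $v_{w_\omega}$.
\item For each $L\in\{A,B,C\}$, Bob outputs $\hat v_L=v_L$ if $L$ is visible, and $\hat v_L=0$ otherwise.
\item For each $\omega$, Bob outputs $(\hat v_\omega,\hat w_\omega)=(v_\omega,w_\omega)$ if the $\omega$-merge is visible, and $(0,0)$ otherwise.
\end{itemize}
The joint law of these outputs is the \emph{frame law}.
\end{definition}

\begin{claim}\label{clm:rational}
The frame law is rational, and can be computed from the words.
\end{claim}

This is routine, and is proved in Appendix~\ref{app:rational}. The main point is that the frame law can be produced in only one way.

\begin{theorem}\label{thm:frame}
Suppose that variables of Alice and Bob, named as in Definition~\ref{def:frame}, have the frame law. Then there are lists $A,B,C$ on disjoint sets of coordinates such that $(v_L,\hat v_L)$ follows $L$ for each $L$, and each $w_\omega$ is a.s.\ the winner of their $\omega$-merge.
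\end{theorem}

\begin{proof}
Each pair $(v_L,\hat v_L)$ attains equality in Theorem~\ref{thm:rigid}, so it follows some list $L$. Fix $\omega$. Likewise, $(v_\omega,\hat v_\omega)$ follows a list $M=(i_n,\sigma_n)_{n\ge1}$. We will show that $w_\omega=\omega_n$ when $M$ stops at time $n$, and that for each letter $L$ of $\omega$ the list $L$ is the subsequence of $M$ at the positions where $\omega_n=L$. This suffices, since the word $(ABC)^\infty$ then shows that the three lists are disjoint.

\medskip\noindent\emph{Step 1: the winner.}
When $M$ is visible, $\hat w_\omega=w_\omega$ a.s. By Claim~\ref{clm:local}, $w_\omega$ is a.s.\ constant on each $[M,n,s]$. Fix a letter $L$ of $\omega$, and let $d_n$ be the number of symbols $s$ for which this constant is $L$. Comparing with the frame law,
\[
\sum_nd_n5^{-n}=\P[w_\omega=L]=\sum_{n:\,\omega_n=L}4\cdot5^{-n}.
\]
The digits on the right are not eventually constant, so this number has only one expansion in base five. Hence $w_\omega=\omega_n$ on every $[M,n,s]$.

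\medskip\noindent\emph{Step 2: $L$ is contained in $M$.}
Let $Z_n$ be the cylinder on which the first $n$ entries of $M$ are blank. By Step 1,
\begin{equation}\label{eq:win}
v_L=\sigma_n(s)\ \text{ a.s.\ on }[M,n,s],\qquad\text{whenever }\omega_n=L .
\end{equation}
Since $L$ occurs infinitely often in $\omega$, the variable $v_L$ is not a.s.\ constant on any $Z_n$.

Let $j(n)$ be the index of the first entry of $L$ that $Z_n$ does not prescribe to be blank. The coordinate of this entry is not among $i_1,\dots,i_n$, because otherwise $v_L$ would be constant on $Z_n$.

Suppose that $\omega_n=L$, and put $j=j(n-1)$. The $j$th entry of $L$ has coordinate $i_n$. Indeed, otherwise its symbol would be free on $[M,n,s]$, contrary to \eqref{eq:win}. By the previous paragraph $j(n)\ne j$, so $j(n)>j$. This means that the $j$th entry of $L$ and the $n$th entry of $M$ have the same blank. By \eqref{eq:win} they are the same entry.

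So the entries of $M$ at positions with $\omega_n=L$ are entries of $L$, in increasing order. Also $j(n)\to\infty$. Therefore every coordinate of $L$ occurs in $M$, with the same blank.

\medskip\noindent\emph{Step 3: $L$ occurs at no other position.}
Let $\omega_n\ne L$, and condition on $M$ being visible and stopping at time $n$. The entries of $L$ at $i_1,\dots,i_{n-1}$ are then blank and seen, so we may delete them from $L$.

If $i_n$ is not a coordinate of $L$, then $L$ is visible with conditional probability $K$. If $i_n$ is the $r$th remaining coordinate of $L$, then that entry is non-blank and seen, and the conditional probability is
\[
\sum_{j<r}4(\delta/5)^j+(\delta/5)^{r-1}=K+(\delta/5)^{r-1}(1-K)>K .
\]
In the frame protocol only the first case occurs, so the frame law satisfies
\[
\P[\hat v_L\ne0\mid\hat v_\omega\ne0,\ w_\omega\ne L]=K .
\]
This probability is an average, with positive weights, over all $n$ with $\omega_n\ne L$. So the second case never occurs.
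\end{proof}

Write $\N=\{1,2,\dots\}$. A \emph{progression} is a subset of $\N^2$ that is either a single pair $\{(a,a')\}$ or has the form $\{(a+bj,\,a'+b'j):j\ge0\}$ with $b,b'\ge1$. Let $\tau_A,\tau_B$ be the stopping times of $A$ and $B$.

\begin{claim}\label{clm:detect}
For each progression $R$ one can compute two words whose merges have different winners exactly when $(\tau_A,\tau_B)\in R$.
\end{claim}

\begin{proof}
For an infinite progression, take
\[
A^{a-1}B^{a'-1}\,\underline{AB}\,\big(A^{b-1}B^{b'-1}\,\underline{AB}\big)^\infty .
\]
For a single pair, take $A^{a-1}B^{a'-1}\,\underline{AB}\,(AB)^\infty$. The second word is obtained by reversing each underlined $AB$.

The two words put the $n$th $A$ and the $n'$th $B$ in different orders exactly when $(n,n')\in R$. The winner is $A$ if the $\tau_A$th $A$ precedes the $\tau_B$th $B$, and is $B$ otherwise.
\end{proof}

The \emph{frame of} a finite family of progressions is the frame of these words together with $(ABC)^\infty$. Alice's output in it determines which of the progressions contain $(\tau_A,\tau_B)$. The output alphabets depend only on the number of progressions.

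\section{Simulation is undecidable}

\subsection{A coloring problem}

An instruction of a two-counter machine either increments a counter and jumps, or tests a counter, decrements it if it is positive, and jumps according to the test. By Minsky's theorem \cite{Min}, there is a fixed such machine for which the set of inputs $a\ge0$ on which it halts, starting with counters $(a,0)$, is complete for the recursively enumerable sets.

Number its states $1,\dots,q$, where $1$ is the initial state and $q$ is the halting state. We may assume that it empties both counters before halting, and that it never halts within one step.

Encode state $p$ with counters $(a,b)$ by the integer $q\,2^a3^b+p$. The instructions then define a map $\phi$ on the integers $qx+p$ with $x\ge1$ and $1\le p<q$. With $\pi\in\{2,3\}$ the prime of the counter, an increment sends $qx+p$ to $q\pi x+p'$. A test sends it to $qx/\pi+p'$ if $\pi$ divides $x$, and to $qx+p''$ otherwise. So the graph of $\phi$ is a finite union of progressions.

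The initial configuration is $n_a=q2^a+1$. The halting configuration is $2q$, where $\phi$ is undefined. Put
\[
\chi(n,n')=\begin{cases}
\phantom{-}1&\text{if }n'=n\text{ or }n'=\phi(n),\\
-1&\text{if }(n,n')=(n_a,2q),\\
\phantom{-}0&\text{otherwise.}
\end{cases}
\]
The first two cases are disjoint. A \emph{coloring} is a map $c:\N\to\{-1,1\}$ such that $c(n')=\chi(n,n')c(n)$ whenever $\chi(n,n')\ne0$.

\begin{claim}\label{clm:color}
A coloring exists if and only if the machine does not halt on $a$.
\end{claim}

\begin{proof}
A coloring is constant along the orbit of $n_a$ and has $c(2q)\ne c(n_a)$, so that orbit cannot reach $2q$. If the machine does not halt, put $c(n)=-1$ exactly when the orbit of $n$ reaches $2q$.
\end{proof}

\subsection{The target distribution}

Take the frame of the following progressions: the diagonal, those that make up the graph of $\phi$, and $\{(n_a,2q)\}$. Then $\chi=\chi(\tau_A,\tau_B)$ is a function of Alice's frame output. We distinguish two cases for Bob's frame output:
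\[
\text{case A: }\ \hat v_A\ne0,\ \hat v_C\ne0,\ \hat v_B=0;
\qquad
\text{case B: }\ \hat v_B\ne0,\ \hat v_C\ne0,\ \hat v_A=0 .
\]

To define the target $Q_a$, draw the frame outputs from the frame law, and draw an independent uniform sign $u$. Append $z$ to Alice's output and $\hat z$ to Bob's, where
\[
z=|\chi|\,u,\qquad
\hat z=\begin{cases}
\phantom{-}u&\text{in case A, and in case B if }\chi\ne-1,\\
-u&\text{in case B if }\chi=-1,\\
\phantom{-}0&\text{otherwise.}
\end{cases}
\]
By Claim~\ref{clm:rational}, $Q_a$ is rational and computable from $a$. Its alphabets do not depend on $a$. Note that the definition does not refer to any coloring.

\begin{claim}\label{clm:complete}
If a coloring exists, then $Q_a$ is simulable.
\end{claim}

\begin{proof}
Let $c$ be a coloring, and run the frame protocol. Each entry has two symbols of each sign; mark one of them $1$ and the other $-1$. Let $r$ be the mark of the symbol at which $C$ stops. Then $r$ is uniform, and is independent of the stopping times, the values and the erasures. These determine all frame outputs.

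Alice appends $z=|\chi|\,r\,c(\tau_A)$. Bob appends $r\,c(\tau_A)$ in case A, $r\,c(\tau_B)$ in case B, and $0$ otherwise. He can do so because he sees the relevant lists.

Put $u=r\,c(\tau_B)$ if $\chi=0$ and Bob is in case B, and $u=r\,c(\tau_A)$ otherwise. Then $u$ is uniform and independent of the frame outputs. Since $c(\tau_B)=\chi\,c(\tau_A)$ whenever $\chi\ne0$, the appended outputs are those in the definition of $Q_a$.
\end{proof}

\begin{claim}\label{clm:sound}
If $Q_a$ is simulable, then a coloring exists.
\end{claim}

\begin{proof}
Take a sequence of protocols whose laws tend to $Q_a$, and let $A,B,C$ be the lists from Theorem~\ref{thm:frame}. Choose one non-blank symbol $s$ for each entry, and write $[L,n]$ for $[L,n,s]$. For a pair with $\chi(n,n')\ne0$, let
\[
Z(n,n')=[A,n]\cap[B,n']\cap[C,1].
\]
On this cylinder Alice's frame output a.s.\ gives $\chi=\chi(n,n')$, and so $z\in\{-1,1\}$.

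For $r\ge1$, let $H(n,r)$ be the event that Bob sees the symbols prescribed by $[A,n]$ and $[C,1]$, and that the first $r$ coordinates of $B$ are erased. On $H(n,r)$ he is a.s.\ in case A. Hence
\begin{equation}\label{eq:agree}
\hat z=z\quad\text{a.s.\ on }Z(n,n')\cap H(n,r).
\end{equation}
Taking $r=n'$, Claim~\ref{clm:local} shows that $z$ is a.s.\ equal to a constant $z(n,n')$ on $Z(n,n')$.

Now take $r=\max(n,n')$. The events $Z(n,n')\cap H(n,r)$ and $Z(n,n)\cap H(n,r)$ differ only in the symbols they prescribe at erased coordinates. So $\hat z$ has the same law on both, and \eqref{eq:agree} gives
\[
z(n,n')=z(n,n).
\]
Next exchange the roles of $A$ and $B$. Bob is then in case B, where $\hat z=\chi z$ whenever $\chi\neq0$. The same argument gives
\[
\chi(n,n')\,z(n,n')=z(n',n').
\]
Thus $c(n)=z(n,n)$ is a coloring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Claims~\ref{clm:color}, \ref{clm:complete} and~\ref{clm:sound}, $Q_a$ is simulable if and only if the machine does not halt on $a$. So the problem is undecidable, and is hard for the co-recursively enumerable sets. Since $\Sim(U,V)$ is closed, Theorem~\ref{thm:gap} shows that the rational laws outside it are recursively enumerable.
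\end{proof}

\section{There is no complete proof system}

In the last section a halting computation made simulation impossible. For Theorem~\ref{thm:proofs} we need a halting computation to provide a counterexample instead. We arrange this by giving the machine a finite supply of time, stored in the exponent of $5$.

\begin{proof}[Proof of Theorem~\ref{thm:proofs}]
Consider $n=qx+p$ with $x\ge1$ and $1\le p\le q$. Call $n$ \emph{accepting} if $p=q$, and \emph{rejecting} if $p<q$ and $5$ does not divide $x$. In the remaining case put $\psi(n)=\phi(qx/5+p)$. Each step of $\psi$ lowers the exponent of $5$ in $x$, so every orbit ends at an accepting or a rejecting number. Let
\[
I_a=\{q2^a(6j+1)+1:\ j\ge0\}.
\]
An orbit starting in $I_a$ runs the machine on input $a$, for at most as many steps as the exponent of $5$ in $6j+1$. This exponent is unbounded. So some orbit starting in $I_a$ accepts if and only if the machine halts on $a$.

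Take the frame of the progressions that make up four sets: the diagonal, the graph of $\psi$, the set $\{(n,n):n\text{ rejecting}\}$, and the set $\{(n,n):n\in I_a\}$. Their number does not depend on $a$. Append bits $z_A,z_B$ to Alice's output and bits $\hat z_A,\hat z_B$ to Bob's. Let $\Pi_a$ consist of the laws whose frame outputs have the frame law, and which satisfy the following with probability one:
\begin{itemize}
\item $\hat z_L=z_L$ whenever $\hat v_L\ne0$, for $L=A,B$;
\item $z_A=z_B$ whenever $\tau_A=\tau_B$;
\item $z_A\le z_B$ whenever $\tau_B=\psi(\tau_A)$;
\item $z_A=0$ whenever $\tau_A=\tau_B$ and this number is rejecting.
\end{itemize}
Here the conditions on $\tau_A,\tau_B$ are read from Alice's frame output, by Claim~\ref{clm:detect}. So $\Pi_a$ is a rational polytope computable from $a$. Let $\mathcal E$ be the event, read in the same way, that $\tau_A=\tau_B\in I_a$ and $z_A=1$.

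Suppose that the machine halts on $a$. Let $c(n)=1$ if the orbit of $n$ accepts, and $c(n)=0$ otherwise. Run the frame protocol with $z_L=c(\tau_L)$. Bob outputs the same bit when $L$ is visible, and $0$ otherwise. This gives a simulable law in $\Pi_a$ with $\P[\mathcal E]>0$.

Suppose that the machine does not halt, and consider any simulable law in $\Pi_a$. Take the lists from Theorem~\ref{thm:frame}. By the first condition and Claim~\ref{clm:local}, $z_L$ is a.s.\ constant on each $[L,n,s]$. By the second condition, this constant $c(n)$ depends neither on $L$ nor on $s$. By the last two, $c(n)\le c(\psi(n))$ and $c$ vanishes at rejecting numbers. Every orbit starting in $I_a$ rejects, so $c$ vanishes on $I_a$. Hence $\P[\mathcal E]=0$.

Thus the statement $(\Pi_a,\mathcal E)$ is true exactly when the machine does not halt on $a$. The set of such $a$ is not recursively enumerable, whereas the set of statements provable in a system with finite checkable proofs is.
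\end{proof}

\appendix

\section{The moment calculation}\label{app:moment}

\begin{proof}[Proof of Claim~\ref{clm:moment}]
Put $\eta=10^{-2}$ and $\theta=10^{-5}$. Let $f_i(s)=\E[F|X_i=s]-\E F$. Then $\E f_i(X_i)=0$ and $\sum_i\E f_i(X_i)^2\le1$. By Fact~\ref{fac:ES},
\[
\E[F|Y]=\E F+H+T+R,\qquad\E R^2\le\delta^2,
\]
where $H$ is the sum of the terms $\xi_if_i(X_i)$ with $|f_i(X_i)|\ge\theta$, and $T$ is the sum of those with $|f_i(X_i)|<\theta$. We bound three bad events.

First, $\P[|R|\ge\eta]\le10^4\delta^2$.

Second, $\E T=-\E H$, so $|\E T|\le\delta/\theta\le\eta$. The variable $T-\E T$ is a sum of independent centered terms, each at most $2\theta$ in absolute value, with total variance at most $\delta$. Its fourth moment is therefore at most $4\theta^2\delta+3\delta^2$, and
\[
\P[|T-\E T|\ge\eta]\le0.04\,\delta+3\cdot10^8\delta^2 .
\]

Third, the expected number of nonzero terms in $H$ is at most $\delta/\theta^2$. By independence, the probability that there are two or more is at most $\delta^2/\theta^4=10^{20}\delta^2$.

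Since $\delta\le10^{-22}$, the three events have total probability at most $0.06\,\delta$. Outside them, $|\E[F|Y]|\ge0.99$ implies that $H$ consists of a single term of absolute value at least $0.95$. In that case Bob has seen a decisive pair, which has probability at most $d\delta/5$.
\end{proof}

\section{The frame law is rational}\label{app:rational}

\begin{proof}[Proof of Claim~\ref{clm:rational}]
For $L\in\{A,B,C\}$, let $\kappa_L$ be the index of the first erased entry of $L$. The six variables $\tau_L,\kappa_L$ are independent and geometric, with rational parameters. The three values $v_L$ are uniform signs, independent of these and of each other.

The list $L$ is visible exactly when $\tau_L<\kappa_L$. Let $p_{\omega,L}(n)$ be the position of the $n$th occurrence of the letter $L$ in $\omega$. The winner of the $\omega$-merge is the letter that minimizes $p_{\omega,L}(\tau_L)$, and the merge is visible exactly when
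\[
\min_Lp_{\omega,L}(\tau_L)<\min_Lp_{\omega,L}(\kappa_L).
\]
Since $\omega$ is eventually periodic, $p_{\omega,L}$ is definable in Presburger arithmetic. So, given the values, each outcome of the frame corresponds to a Presburger definable subset of $\N^6$.

Every such set is a finite disjoint union of sets of the form
\[
\{b+n_1e_1+\dots+n_re_r:\ n_1,\dots,n_r\ge0\},
\]
where the $e_j$ are linearly independent vectors of nonnegative integers \cite{GS,Ito}. A decomposition can be found by search, because Presburger arithmetic is decidable. The probability of each piece is a rational multiple of a product of convergent geometric series with rational ratios.
\end{proof}

\end{document}
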